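\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.33in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\lra}{\longrightarrow}

\title{A short proof of the surjectivity conjectures of Dupont and Monod}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this note we reprove the theorem of Kupers, Rudenko, and Sierra that every real continuous cohomology class of a connected semisimple Lie group with finite centre has a bounded representative. We construct simplices in the symmetric space over which each invariant form has uniformly bounded integral. The argument treats all groups and all degrees at once, and uses no polylogarithms, characteristic classes, or classification.
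\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The \emph{continuous cohomology} $H^*_{\mathrm{cts}}(G;\R)$ of a topological group $G$ is defined by the complex of continuous functions $G^{p+1} \to \R$ that are invariant under diagonal left translation, with differential
\[(dc)(g_0,\ldots,g_{p+1}) = \sum_{i=0}^{p+1} (-1)^i c(g_0,\ldots,\widehat{g_i},\ldots,g_{p+1}).\]
The bounded functions form a subcomplex, which defines the \emph{bounded continuous cohomology} $H^*_{\mathrm{bd,cts}}(G;\R)$, and its inclusion induces a comparison map. Questions of Dupont \cite[Remark 3]{Dup79} and Monod \cite[Problem A$'$]{Mon06} led to the conjecture that this map is onto for semisimple groups. This was recently proved by Kupers, Rudenko, and Sierra \cite{KRS26b}, and we give a short proof of their result.

\begin{atheorem}\label{thm:main}
For every connected semisimple Lie group $G$ with finite centre, the comparison map
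\[H^*_{\mathrm{bd,cts}}(G;\R) \lra H^*_{\mathrm{cts}}(G;\R)\]
is surjective.
\end{atheorem}

Let $X = G/K$ be the symmetric space of $G$. A \emph{filling} assigns to each tuple $(g_0,\ldots,g_p)$ a smooth simplex $\sigma(g_0,\ldots,g_p) \colon \Delta^p \to X$, equivariantly and compatibly with faces (Definition \ref{def:filling}). By van Est's theorem, every continuous class is obtained by integrating an invariant form over these simplices. Theorem \ref{thm:main} is therefore a consequence of the following estimate.

\begin{atheorem}\label{thm:bound}
For $G$ as above, there is a filling $\sigma$ such that every $G$-invariant $p$-form $\omega$ on $X$ satisfies
\[\sup_{g_0,\ldots,g_p \in G} \int_{\Delta^p} \big|\sigma(g_0,\ldots,g_p)^*\omega\big| < \infty.\]
\end{atheorem}

\begin{remark*}\,
\begin{enumerate}[(i)]
\item The proof in \cite{KRS26b} bounds the Borel classes of $\mathrm{SL}_n(\mathbb{C})$ using the polylogarithmic cocycles of \cite{KRS26a}, Hodge correlators, and an extension criterion of Goncharov. It then goes through the classification of simple Lie algebras, using work of Hartnick and Ott \cite{HO12} that rests on Gromov's theorem on characteristic classes \cite{Gro82}. We use none of these results. Our inputs are the Cartan decomposition, van Est's theorem, and four textbook facts about semialgebraic sets.
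\item The closest earlier work in method is that of Lafont and Wang \cite{LW19}. Building on \cite{BCG95,LS06}, they used barycentric simplices to prove surjectivity in a range of degrees near $\dim X$. We use a different barycentre, and we bound the pullback of $\omega$ rather than the Jacobian of the simplex.
\item Our simplices are projections to $X$ of affine simplices of positive definite matrices. Integrals over the latter were studied in \cite{Buc07b,Bro21,Roj26}, and the related integrals over torus orbits in \cite{GM82}. Semialgebraic geometry was used to bound characteristic classes in \cite{Gro82,Buc07a}.
\item Dupont's original question concerns geodesic simplices, and we make no claim about those. The comparison map need not be injective \cite{KRS26c}.
\end{enumerate}
\end{remark*}

The proof has three steps. First, we define simplices by minimising a convex function on $X$. In logarithmic coordinates $s \in \R^p$ on a simplex, the pullback of $\omega$ then has the form $f(w(s))\,ds$. Here $f$ is a continuous function on a compact space $M$, and only the map $w \colon \R^p \to M$ depends on the vertices. Second, we find a bounded map $m \colon M \to \R^p$ such that $s \mapsto m(w(s))$ has invertible derivative wherever $f(w(s)) \neq 0$. The reason is that a direction in the kernel gives a tangent vector to the simplex that commutes with all the others, which forces $\omega$ to vanish. Third, a bounded semialgebraic map cannot expand on a large region. This gives a bound $O(\log^p(1/\delta))$ on the volume of the region where $|f(w(s))| \geq \delta$, and we integrate over $\delta$.

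\subsection{Applications} We mention two consequences; further ones are listed in \cite[Section 1.1]{KRS26b}.
\begin{enumerate}[(a)]
\item For any homomorphism from a discrete group $\Gamma$ to $G$, the classes in $H^*(\Gamma;\R)$ pulled back from $H^*_{\mathrm{cts}}(G;\R)$ are bounded.
\item For the volume form, Theorem \ref{thm:bound} bounds the volumes of top-dimensional simplices. An estimate of this kind is the main step in proving that closed locally symmetric spaces of noncompact type have positive simplicial volume \cite{LS06,Buc07b}.
\end{enumerate}

\section{Invariant forms and the van Est isomorphism}
In this section we fix notation, state van Est's theorem, and prove the one property of invariant forms that we need. Throughout, $G$ is a connected semisimple Lie group with finite centre.

\subsection{The Cartan decomposition}\label{sec:cartan}
Our reference is \cite{Hel01}. Let $K \subseteq G$ be a maximal compact subgroup, $\fr{g} = \fr{k} \oplus \fr{p}$ the Cartan decomposition, $\theta$ the Cartan involution, and $B$ the Killing form. We write $V$ for $\fr{g}$ with the inner product $\langle x,y \rangle = -B(x,\theta y)$ and the adjoint action of $G$, and we set $n = \dim V$. Then $K$ acts on $V$ orthogonally, and $\fr{p}$ acts by traceless symmetric operators which interchange $\fr{k}$ and $\fr{p}$. Since $\ad$ is an isomorphism from $\fr{g}$ onto its derivations, it identifies $\fr{p}$ with the space of symmetric derivations.

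The map $Z \mapsto \exp(Z)K$ is a diffeomorphism $\fr{p} \to X$, so any two points of $X$ lie on a geodesic $t \mapsto g\exp(tZ)K$. The logarithm of a positive definite symmetric automorphism of $\fr{g}$ is a derivation, as one sees on eigenspaces. Hence $\Ad$ identifies $P \coloneqq \exp(\fr{p})$ with the set of such automorphisms, which is a semialgebraic set of matrices.

\subsection{The van Est isomorphism}
Let $\Delta^p$ be the standard simplex, with barycentric coordinates $t_0,\ldots,t_p$.

\begin{definition}\label{def:filling}
A \emph{filling} is a collection of smooth $G$-equivariant maps $\sigma \colon G^{p+1} \times \Delta^p \to X$, one for each $p \geq 0$, such that the restriction of $\sigma(g_0,\ldots,g_p) \colon \Delta^p \to X$ to the face $t_i=0$ is $\sigma(g_0,\ldots,\widehat{g_i},\ldots,g_p)$.
\end{definition}

\begin{theorem}[van Est]\label{thm:van-est}
Let $\sigma$ be a filling. Every class in $H^p_{\mathrm{cts}}(G;\R)$ is represented by
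\[(g_0,\ldots,g_p) \longmapsto \int_{\Delta^p} \sigma(g_0,\ldots,g_p)^*\omega\]
for some closed $G$-invariant $p$-form $\omega$ on $X$.
\end{theorem}

This is often stated for geodesic simplices, so let us recall why any filling will do. The complexes $\Omega^*(X)$ and $C(G^{*+1},\R)$ are strong resolutions of $\R$ by relatively injective continuous $G$-modules. A continuous equivariant chain map between two such resolutions that extends the identity of $\R$ induces an isomorphism on the cohomology of invariants. For both statements, see \cite[Chapter III]{Gui80} or \cite[Chapter IX]{BW00}. By Stokes' theorem, integration over $\sigma$ is such a chain map.

\subsection{A vanishing property of invariant forms}
We identify $G$-invariant forms on $X$ with $K$-invariant alternating forms on $\fr{p}$. The next lemma is a Casimir computation in the spirit of Kostant \cite{Kos65}.

\begin{lemma}\label{lem:vanishing}
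Let $\omega$ be an invariant form of degree $p \geq 1$. If $Z \in \fr{p}$ commutes with each of $Y_2,\ldots,Y_p \in \fr{p}$, then $\omega(Z,Y_2,\ldots,Y_p)=0$.
\end{lemma}

\begin{proof}
Let $(E_a)$ be an orthonormal basis of $\fr{p}$. The element $[Z,E_a] \in \fr{k}$ annihilates $\omega$. Evaluating this identity on $(E_a,Y_2,\ldots,Y_p)$ and summing over $a$ gives
\[\omega\Big(\sum_a [[Z,E_a],E_a],Y_2,\ldots,Y_p\Big) = \sum_{j=2}^p \sum_a \omega(E_a,Y_2,\ldots,\ad_{Y_j}\ad_Z E_a,\ldots,Y_p),\]
where $\ad_{Y_j}\ad_Z E_a$ replaces $Y_j$. The operator $\ad_{Y_j}\ad_Z$ preserves $\fr{p}$, and it is symmetric because it is a product of commuting symmetric operators. Thus $\sum_a E_a \wedge \ad_{Y_j}\ad_Z E_a = 0$, and the right side vanishes.

It remains to see that $\sum_a [[Z,E_a],E_a] = Z/2$. For $Y \in \fr{p}$ we have
\[\sum_a B([[Z,E_a],E_a],Y) = \sum_a \langle \ad_Z E_a,\ad_Y E_a \rangle = \tfrac12 \operatorname{tr}(\ad_Z \ad_Y) = \tfrac12 B(Z,Y).\]
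The middle equality holds because each of $\ad_Z$ and $\ad_Y$ consists of a block $\fr{p} \to \fr{k}$ and its transpose.
\end{proof}

\section{The construction of the simplices}
In this section we construct the filling by minimising a function of Kempf--Ness type \cite{KN79}. Two further ideas come from geometric invariant theory. We compactify a space of linear maps using all exterior powers, as for complete collineations \cite{Tha99}, and we weight these generically, as one does to exclude strictly semistable points \cite{DH98}. No results from that theory are needed.

\subsection{A convex function}
Fix positive real numbers $c_1,\ldots,c_n$ that are \emph{linearly independent over $\Q$}. For $p \geq 0$, let $U$ be the space of surjective linear maps $u = (u_0,\ldots,u_p) \colon V^{p+1} \to V$. It has commuting actions of $g \in G$ and $s \in \R^p$, given by
\[gu = (\Ad(g)u_0,\ldots,\Ad(g)u_p), \qquad s \cdot u = (u_0,e^{s_1}u_1,\ldots,e^{s_p}u_p).\]
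For $1 \leq k \leq n$, give $W_k \coloneqq \mathrm{Hom}(\Lambda^k (V^{p+1}),\Lambda^k V)$ the Hilbert--Schmidt inner product, and define
\[F \colon U \lra \R, \qquad F(u) \coloneqq \sum_{k=1}^n c_k \log \|\Lambda^k u\|.\]
Concretely, $\|\Lambda^k u\|^2$ is the sum of the squares of the $(k \times k)$-minors of $u$ in orthonormal bases.

The group $G$ acts linearly on $W_k$ by postcomposition and $\R^p$ acts by precomposition, so that $u \mapsto \Lambda^k u$ is equivariant. In the derived action of the Lie algebra $\R^p \oplus \fr{g}$, the subalgebra $\fr{k}$ acts by skew-symmetric operators and the subspace $\fr{q} \coloneqq \R^p \oplus \fr{p}$ acts by symmetric operators.

Let $S$ be the product of the unit spheres of $W_1,\ldots,W_n$. For $u \in U$, let $[u] \in S$ be the point with components $\Lambda^k u/\|\Lambda^k u\|$. For $w = (w_1,\ldots,w_n) \in S$ and $\xi,\eta \in \fr{q}$, we set
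\begin{align*}
\mu_w(\xi) &\coloneqq \sum_k c_k \langle \xi w_k,w_k \rangle, \\
Q_w(\xi,\eta) &\coloneqq \sum_k c_k \big(\langle \xi w_k,\eta w_k \rangle - \langle \xi w_k,w_k \rangle \langle \eta w_k,w_k \rangle\big).
\end{align*}
By the Cauchy--Schwarz inequality $Q_w(\xi,\xi) \geq 0$, with equality if and only if every $w_k$ is an eigenvector of $\xi$.

These expressions compute the derivatives of $F$. Suppose a path $u(t)$ in $U$ has velocity $(\xi+A)u$ at some time, with $\xi \in \fr{q}$ and $A \in \fr{k}$. At that time $w=[u]$ satisfies $\dot{w}_k = (\xi+A)w_k - \langle \xi w_k,w_k \rangle w_k$, and for fixed $\eta \in \fr{q}$ we have
\begin{equation}\label{eqn:derivatives}
\frac{d}{dt}F(u) = \mu_w(\xi), \qquad \frac{d}{dt}\mu_w(\eta) = 2Q_w(\xi,\eta) + \mu_w([\eta,A]).
\end{equation}

\subsection{Nondegeneracy}
Let $\overline{U} \subseteq S$ be the closure of $\{[u] \mid u \in U\}$. Our estimates will be uniform because the following space is compact:
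\[M \coloneqq \{w \in \overline{U} \mid \mu_w(Z) = 0 \text{ for all } Z \in \fr{p}\}.\]
The function $F$ was chosen to make the next lemma true. The use of $\Q$-linear functionals in its proof is borrowed from the usual proof of Cartan's criterion \cite[Section 4.3]{Hum72}.

\begin{lemma}\label{lem:nondegenerate}
For every $w \in M$, the form $Q_w$ is positive definite on $\fr{p}$.
\end{lemma}

\begin{proof}
We claim there are orthonormal vectors $y_1,\ldots,y_n \in V^{p+1}$ and an orthonormal basis $e_1,\ldots,e_n$ of $V$ such that for all $k$
\[w_k(y_1 \wedge \cdots \wedge y_k) = a_k\, e_1 \wedge \cdots \wedge e_k \qquad \text{with } \tbinom{n}{k}^{-1/2} \leq a_k \leq 1.\]
For $w=[u]$, take a singular value decomposition of $u$ with the singular values in decreasing order. Then $a_k$ is the largest of the $\binom{n}{k}$ nonzero singular values of $w_k$, whose squares sum to $1$. The data $(y_i,e_i,a_k)$ range over a compact set, so the claim extends to all $w \in \overline{U}$.

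Now suppose that $Z \in \fr{p}$ satisfies $Q_w(Z,Z)=0$, so that $Zw_k = \lambda_k w_k$ for some $\lambda_k \in \R$. This says that $Z$ acts by $\lambda_k$ on the image of $w_k$, which contains $e_1 \wedge \cdots \wedge e_k$. Hence $\ad_Z$ is triangular in the basis $(e_i)$. Being symmetric, it is diagonal, and its entries $z_1,\ldots,z_n$ satisfy $\lambda_k = z_1+\cdots+z_k$.

Let $\tau \colon \R \to \Q$ be any $\Q$-linear map. A diagonal matrix with entries $d_i$ is a derivation if and only if $d_i+d_j=d_l$ whenever $\langle [e_i,e_j],e_l \rangle \neq 0$. So the diagonal matrix with entries $\tau(z_i)$ is again a symmetric derivation, and equals $\ad_{Z'}$ for some $Z' \in \fr{p}$. By additivity of $\tau$, the element $Z'$ acts by $\tau(\lambda_k)$ on the $\lambda_k$-eigenspace of $Z$ in $\Lambda^k V$. As $w \in M$, we get
\[0 = \mu_w(Z') = \sum_k c_k\, \tau(\lambda_k).\]
The $c_k$ are linearly independent over $\Q$, so every $\tau(\lambda_k)$ vanishes. Since $\tau$ was arbitrary, every $\lambda_k$ vanishes, and thus $Z=0$.
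\end{proof}

\subsection{The filling}
We can now define our barycentre.

\begin{lemma}\label{lem:barycentre}
For each $u \in U$, the function $F_u(gK) \coloneqq F(g^{-1}u)$ on $X$ has a unique critical point $b(u)$, and $b(u) = gK$ if and only if $[g^{-1}u] \in M$. The map $b \colon U \to X$ is smooth and $G$-equivariant.
\end{lemma}

\begin{proof}
The function $F_u$ is well defined because $K$ acts orthogonally. If $u'$ is a right inverse of $u$, then
\[\|\Lambda^k \Ad(g^{-1})\| \leq \|\Lambda^k(g^{-1}u)\|\,\|\Lambda^k u'\|.\]
The left side is at least $1$, as $\Ad(g^{-1})$ has determinant $1$. Hence $F_u(\exp(Z)K) \geq c_1 \log \|e^{-\ad_Z}\| - C_u$ for some constant $C_u$. This tends to infinity with $Z \in \fr{p}$, because $\ad_Z$ is symmetric and traceless. So $F_u$ attains a minimum.

By \eqref{eqn:derivatives}, the first two derivatives of $F_u$ along a geodesic $g\exp(tZ)K$ are $-\mu_w(Z)$ and $2Q_w(Z,Z)$, where $w = [\exp(-tZ)g^{-1}u]$. Thus $F_u$ is convex along geodesics, and $gK$ is critical exactly when $[g^{-1}u] \in M$. By Lemma \ref{lem:nondegenerate}, the Hessian at each critical point is positive definite. There cannot be two critical points, since by convexity $F_u$ would be constant on the segment joining them. Smoothness of $b$ follows from the implicit function theorem, and equivariance from uniqueness.
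\end{proof}

We define
\begin{equation}\label{eqn:filling}
\sigma(g_0,\ldots,g_p)(t_0,\ldots,t_p) \coloneqq b\big(t_0\Ad(g_0),\ldots,t_p\Ad(g_p)\big).
\end{equation}
The argument of $b$ is surjective as soon as some $t_i \neq 0$, so $\sigma$ is smooth on all of $G^{p+1} \times \Delta^p$. It is equivariant because $b$ is. It is compatible with faces because deleting a zero block of $u$ does not change the function $F_u$. Hence $\sigma$ is a filling.

\section{The proof of Theorems \ref{thm:main} and \ref{thm:bound}}
In this section we show that the filling \eqref{eqn:filling} satisfies Theorem \ref{thm:bound}. Degree $0$ is trivial, so we fix an invariant form $\omega$ of degree $p \geq 1$.

\subsection{The integrand}
Let $w \in M$. By Lemma \ref{lem:nondegenerate}, there is a unique linear map $\pi_w \colon \R^p \to \fr{p}$ such that
\begin{equation}\label{eqn:projection}
Q_w(v-\pi_w v,Z) = 0 \qquad \text{for all } v \in \R^p \text{ and } Z \in \fr{p}.
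\end{equation}
Writing $\varepsilon_1,\ldots,\varepsilon_p$ for the standard basis of $\R^p$, we set
\begin{align*}
f(w) &\coloneqq \omega(\pi_w \varepsilon_1,\ldots,\pi_w \varepsilon_p), \\
m(w) &\coloneqq (\mu_w(\varepsilon_1),\ldots,\mu_w(\varepsilon_p)), \\
q_w(v) &\coloneqq Q_w(v-\pi_w v,v-\pi_w v).
\end{align*}
By Cramer's rule, these are rational functions of $w$ whose denominators do not vanish on $M$. In particular they are continuous, and $f$ and $m$ are bounded.

For $u \in U$, let $h(u) \in P$ be the element with $b(u) = h(u)K$, and define
\[\rho \colon U \lra M, \qquad \rho(u) \coloneqq [h(u)^{-1}u].\]
We write $\partial_v$ for the derivative with respect to $s \in \R^p$ in the direction $v$.

\begin{lemma}\label{lem:integrand}
Fix $u \in U$ and put $w(s) = \rho(s \cdot u)$.
\begin{enumerate}[(i)]
\item The pullback of $\omega$ along $s \mapsto b(s \cdot u)$ is $f(w(s))\,ds_1 \wedge \cdots \wedge ds_p$.
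\item For all $v \in \R^p$ we have $\langle \partial_v\, m(w(s)),v \rangle = 2q_{w(s)}(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Abbreviate $h = h(s \cdot u)$ and $w = w(s)$, and write $h^{-1}\partial_v h = Y+A$ with $Y \in \fr{p}$ and $A \in \fr{k}$. Then $Y$ is the tangent vector $\partial_v\, b(s \cdot u)$, translated to the base point by $h^{-1}$. The derivative of $h^{-1}(s \cdot u)$ in the direction $v$ is given by the action of $v-Y-A$. For $\eta \in \fr{q}$ we have $[\eta,A] \in \fr{p}$, and $\mu_w$ vanishes on $\fr{p}$, so \eqref{eqn:derivatives} becomes
\[\partial_v\, \mu_w(\eta) = 2Q_w(v-Y,\eta).\]
For $\eta \in \fr{p}$ the left side is zero. Hence $Y = \pi_w v$, which proves (i). Taking $\eta=v$ and using \eqref{eqn:projection} proves (ii).
\end{proof}

\begin{lemma}\label{lem:definite}
If $w \in M$ and $f(w) \neq 0$, then $q_w$ is positive definite.
\end{lemma}

\begin{proof}
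We know that $q_w \geq 0$. Suppose that $q_w(v)=0$ for some $v \neq 0$, and put $Z = \pi_w v$ and $\xi = v-Z$. Then $\xi w_k = \lambda_k w_k$ for some $\lambda_k \in \R$. Consider the operator $D = \ad_\xi^2$ on $\fr{q}$. As $\R^p$ is central in $\R^p \oplus \fr{g}$, it is zero on $\R^p$ and restricts to $\ad_Z^2 \colon \fr{p} \to \fr{p}$.

For $\eta \in \fr{q}$ we have $(D\eta)w_k = (\xi-\lambda_k)^2 \eta w_k$, and this vector is orthogonal to $w_k$. Therefore
\[Q_w(D\eta,\eta') = \sum_k c_k \big\langle (\xi-\lambda_k)\eta w_k,(\xi-\lambda_k)\eta' w_k \big\rangle = Q_w(\eta,D\eta')\]
for all $\eta,\eta' \in \fr{q}$. Now let $v' \in \R^p$ and $Y = \pi_w v'$. This symmetry and \eqref{eqn:projection} give
\[Q_w(DY,DY) = Q_w(Y,D^2Y) = Q_w(v',D^2Y) = Q_w(Dv',DY) = 0.\]
By Lemma \ref{lem:nondegenerate} we get $\ad_Z^2 Y = 0$, and so $[Z,Y]=0$ because $\ad_Z$ is symmetric.

Thus $\pi_w v$ commutes with the whole image of $\pi_w$. Extend $v$ to a basis $v,v_2,\ldots,v_p$ of $\R^p$. Lemma \ref{lem:vanishing} gives $\omega(\pi_w v,\pi_w v_2,\ldots,\pi_w v_p)=0$, so $f(w)=0$.
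\end{proof}

\subsection{The uniform bound}
It remains to check the hypotheses of the integrability criterion proved in Appendix \ref{sec:criterion}.

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Multiplying $u$ by a positive scalar adds a constant to $F_u$, and so does not change $b(u)$. In the coordinates $s_i = \log(t_i/t_0)$ on the interior of $\Delta^p$, the simplex \eqref{eqn:filling} is therefore the map $s \mapsto b(s \cdot u)$ with $u = (\Ad(g_0),\ldots,\Ad(g_p))$. Define bounded maps on $U \times \R^p$ by
\[\varphi(u,s) \coloneqq f(\rho(s \cdot u)), \qquad \psi(u,s) \coloneqq m(\rho(s \cdot u)).\]
By Lemma \ref{lem:integrand} (i), it suffices to bound $\int_{\R^p} |\varphi(u,s)|\,ds$ independently of $u \in U$.

By Lemma \ref{lem:barycentre}, the graph of $h$ is cut out of the semialgebraic set $U \times P$ by the equations $\mu_{[h^{-1}u]}(Z)=0$, with $Z$ running over a basis of $\fr{p}$. These equations are rational in the matrix entries of $u$ and $h$, since the real numbers $c_k$ occur in them only as coefficients. So $h$ and $\rho$ are semialgebraic. It follows that $\varphi$ and $\psi$ are semialgebraic functions of $(u,e^{s_1},\ldots,e^{s_p})$. They are smooth because $b$ is.

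For $\delta>0$, the set $\{w \in M \mid |f(w)| \geq \delta\}$ is compact. By Lemma \ref{lem:definite}, there is thus a $\kappa>0$ such that $2q_w(v) \geq \kappa\|v\|^2$ for all $w$ in this set and all $v \in \R^p$. By Lemma \ref{lem:integrand} (ii), we get $\|\partial_v \psi(u,s)\| \geq \kappa\|v\|$ whenever $|\varphi(u,s)| \geq \delta$. Proposition \ref{prop:criterion} now gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Applied to the filling \eqref{eqn:filling}, Theorem \ref{thm:van-est} represents each class by a continuous cocycle. This cocycle is bounded by Theorem \ref{thm:bound}.
\end{proof}

\appendix

\section{An integrability criterion}\label{sec:criterion}
Here we prove the criterion used above, which involves no Lie theory. A subset of $\R^a$ is \emph{semialgebraic} if it is a finite Boolean combination of sets defined by polynomial inequalities with real coefficients, and a map is semialgebraic if its graph is. We use the following standard facts.
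\begin{enumerate}[(1)]
\item \emph{Tarski--Seidenberg.} A set defined from semialgebraic sets by a first-order formula is semialgebraic \cite[Proposition 2.2.4]{BCR98}. This covers images, compositions, and suprema that are finite.
\item \emph{Choice.} If $E \subseteq \R^a \times \R^b$ is semialgebraic, then the projection of $E$ onto its image in $\R^a$ has a semialgebraic section \cite[Chapter 6, \S 1]{vdD98}.
\item \emph{Monotonicity in families.} Let $I \subseteq \R^a \times \R$ and $\beta \colon I \to \R^b$ be semialgebraic. There is an $N$ such that each fibre $I_x \subseteq \R$ is a union of at most $N$ sets, each of which is a point or an open interval on which all coordinates of $\beta(x,-)$ are $C^1$ and weakly monotone. This is $C^1$ cell decomposition \cite[Chapter 7, \S 3]{vdD98}, refined by the signs of the derivatives in the last variable.
\item \emph{Polynomial growth.} A semialgebraic function $R \colon (0,\infty) \to \R$ satisfies $|R(\delta)| \leq \delta^{-d}$ for some $d>0$ and all sufficiently small $\delta$ \cite[Proposition 2.6.1]{BCR98}.
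\end{enumerate}

\begin{proposition}\label{prop:criterion}
Let $U$ be a semialgebraic set and $p \geq 1$. Let $\varphi \colon U \times \R^p \to \R$ and $\psi \colon U \times \R^p \to \R^p$ be bounded maps that are semialgebraic as functions of $(u,e^{s_1},\ldots,e^{s_p})$, with $\psi$ of class $C^1$ in $s$. Suppose that for each $\delta>0$ there is a $\kappa(\delta)>0$ such that for all $u$, $s$, and $v$
\[|\varphi(u,s)| \geq \delta \quad \Longrightarrow \quad \|\partial_v \psi(u,s)\| \geq \kappa(\delta)\|v\|.\]
Then $\sup_{u \in U} \int_{\R^p} |\varphi(u,s)|\,ds < \infty$.
\end{proposition}

\begin{proof}
Let $E(u,\delta) \coloneqq \{s \in \R^p \mid |\varphi(u,s)| \geq \delta\}$. Fix $1 \leq j \leq p$, and let $I(u,\delta) \subseteq \R$ be the projection of $E(u,\delta)$ to the $j$th coordinate. After exponentiating the coordinates $s_i$, these sets form semialgebraic families with parameters $(u,\delta)$. This change of coordinates preserves intervals, monotonicity, and being $C^1$.

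\smallskip

\noindent\emph{Step 1: the measure of $I(u,\delta)$ is bounded in terms of $\delta$.} By (2) there are sections $\gamma = \gamma_{u,\delta} \colon I(u,\delta) \to E(u,\delta)$ of the projection, which form a semialgebraic family in the exponentiated coordinates. Put $\beta(r) = \psi(u,\gamma(r))$. By (3) there is an $N$, independent of $u$ and $\delta$, such that $I(u,\delta)$ is a union of at most $N$ points and open intervals, on each of which $\gamma$ is $C^1$ and every coordinate $\beta_i$ is monotone.

Let $J$ be one of these intervals. The $j$th coordinate of $\gamma(r)$ is $r$, so on $J$ we have $\|\gamma'\| \geq 1$ and hence $\|\beta'\| \geq \kappa(\delta)$. Therefore
\[\kappa(\delta)\,\mathrm{length}(J) \leq \sum_{i=1}^p \int_J |\beta_i'(r)|\,dr \leq 2p \sup\|\psi\|,\]
and $I(u,\delta)$ has measure at most $2pN\sup\|\psi\|/\kappa(\delta)$.

\smallskip

\noindent\emph{Step 2: the bound is logarithmic.} By Step 1, the quantity
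\[R(\delta) \coloneqq \sup\Big(\{1\} \cup \big\{e^{r'}/e^{r} \;\big|\; r<r' \text{ and } [r,r'] \subseteq I(u,\delta) \text{ for some } u \in U\big\}\Big)\]
is finite. It is a semialgebraic function of $\delta$ by (1), so $R(\delta) \leq \delta^{-d}$ for small $\delta$ by (4). For such $\delta$, each interval $J$ in Step 1 has length at most $d\log(1/\delta)$. Thus $I(u,\delta)$ has measure at most $Nd\log(1/\delta)$ for every $u$.

\smallskip

\noindent\emph{Step 3: integration.} The set $E(u,\delta)$ lies in the product of its $p$ coordinate projections. Applying Step 2 to each of them, we find $C>0$ and $0<\delta_0<1$ such that
\[\mathrm{vol}\,E(u,\delta) \leq C\log^p(1/\delta) \qquad \text{for all } u \in U \text{ and } 0<\delta \leq \delta_0.\]
Since $E(u,\delta)$ shrinks as $\delta$ grows, we conclude that
\begin{align*}
\int_{\R^p} |\varphi(u,s)|\,ds &= \int_0^{\sup|\varphi|} \mathrm{vol}\,E(u,\delta)\,d\delta \\
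&\leq C\int_0^{\delta_0} \log^p(1/\delta)\,d\delta + C\log^p(1/\delta_0)\sup|\varphi|.
\end{align*}
The last expression is finite and does not depend on $u$.
\end{proof}

\end{document}
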